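\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\PR}{\mathrm P_{\R}}
\newcommand{\PHR}{\mathrm{PH}_{\R}}
\newcommand{\SP}{\#\mathrm P_{\R}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\bigskip\noindent\textbf{Step #1.}}
\newcommand{\proofof}[1]{\medskip\noindent\textsc{Proof of #1.}\quad}

\title{\bf Zero Counting and Quantifier Alternation:\\ A Toda Theorem over the Reals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quote}\small
{\bf Abstract.} We show that a real sentence with a fixed number of quantifier blocks can be turned, in polynomial time, into one whose quantifiers range over the finitely many real zeros of a single quadratic system. Two analogues of Toda's theorem follow. In the Blum--Shub--Smale model, $\PHR\subseteq\PR^{\SP^{\SP}}$, where $\SP$ is the class for which zero counting is complete. In the Turing model, the whole hierarchy of real sentences with bounded alternation lies in one fixed level of the counting hierarchy.
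\end{quote}

\section{Introduction}

\subsection{Overview}

In \cite{CKMW1,CKMW2,CKMW3}, Cucker, Krick, Malajovich and Wschebor designed a numerical algorithm that counts the real zeros of a polynomial system, and they analyzed it through a condition number. There is a structural reason to single out this problem. It is the basic complete problem for $\SP$, the real counterpart of Valiant's counting class \cite{Meer,BC06}. One would therefore like to know how much can be computed by counting real zeros.

Over bits, the answer is Toda's theorem \cite{Toda}: counting simulates any fixed number of quantifier alternations. The question of a real analogue goes back to \cite{Meer,BC06}. It is easy to decide $k$ blocks of real quantifiers with $k$ nested counting oracles. The issue is whether the nesting can be made independent of $k$. Toda's proof does not carry over, because it hashes witnesses. Real witnesses form a continuum, and even a finite set of them can be arbitrarily clustered.

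We prove that two nested counting oracles suffice for every $k$. We also prove that, for integer inputs, one level of the classical counting hierarchy suffices for every $k$. Both are worst-case results, and they apply to ill-posed inputs as well.

The idea is to regard a sentence as a game. We first modify the game so that both players have continuous, nearly optimal strategies. A linking argument then shows that good moves are found among the nondegenerate zeros of one explicit system, however many times the players alternate. There are only exponentially many such zeros, so they can be given short names, and Toda's theorem applies to the names.

\subsection{Basic definitions and main results}

We use the machines over $\R$ of \cite{BCSS}. A set is in $\PHR$ if it is obtained from a set in $\PR$ by a fixed number of blocks of real quantifiers, each with polynomially many variables. A function with values in $\mathbb N\cup\{\infty\}$ is in $\SP$ if it has the form
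$$a\mapsto\#\{x\in\R^{p(|a|)}:(a,x)\in B\}$$
for a polynomial $p$ and a set $B\in\PR$. If the machine deciding $B$ may call a function in $\SP$, on real arguments, we get the class $\SP^{\SP}$.

In the Turing model, $\Sigma_k\R$ is the class of languages that reduce in polynomial time to the truth of sentences with integer coefficients and $k$ alternating blocks of real quantifiers, the first one existential \cite{SS}. The counting hierarchy $\mathrm{CH}\subseteq\mathrm{PSPACE}$ is the union of the classes $\mathrm C_0\mathrm P=\mathrm P$ and $\mathrm C_{j+1}\mathrm P=\mathrm{PP}^{\mathrm C_j\mathrm P}$. We use Toda's theorem in the form
\begin{equation}\label{toda}
\mathrm{PH}^O\subseteq\mathrm P^{\#\mathrm P^O}\qquad\text{for every oracle }O.
\end{equation}
Its proof is uniform in the oracle: the machines on the right depend on the machine on the left, but not on $O$.

\begin{theorem}\label{bss}
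$\PHR\subseteq\PR^{\SP^{\SP}}$.
\end{theorem}

\begin{theorem}\label{turing}
There is an absolute constant $c$ with the following properties.
\begin{description}
\item[(i)] $\Sigma_k\R\subseteq\mathrm C_c\mathrm P$ for every $k$.
\item[(ii)] The number of real zeros, possibly infinite, of a system of integer polynomials can be computed in polynomial time with an oracle in $\mathrm C_c\mathrm P$.
\end{description}
\end{theorem}

In particular, no class $\Sigma_k\R$ contains a PSPACE-hard problem unless CH collapses.

We will derive these theorems from a statement that does not mention oracles. A \emph{$k$-block sentence} is one of the form
\begin{equation}\label{sentence}
Q_1x_1\in\R^{n_1}\ \cdots\ Q_kx_k\in\R^{n_k}\quad F(x_1,\dots,x_k)=0,
\end{equation}
where $Q_j\in\{\exists,\forall\}$ and $F$ is a real polynomial of degree at most $4$. Every set in $\PHR$ reduces in polynomial time to the truth of $k$-block sentences, for some $k$. It suffices to add a last existential block that records the computation \cite{BCSS}. In the same way, every class $\Sigma_j\R$ reduces to such sentences with integer coefficients. This includes sentences whose polynomials are given by arithmetic circuits.

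\begin{theorem}\label{main}
Fix $k$. There is a polynomial time algorithm, without machine constants, which takes a $k$-block sentence and returns
\begin{description}
\item[(i)] a system $f$ of quadratic equations whose real zero set $V$ is finite and nonempty;
\item[(ii)] an equivalent sentence
\begin{equation}\label{finite}
Q'_1\pi_1\in V\ \cdots\ Q'_{2k+2}\pi_{2k+2}\in V\quad\Psi(\pi_1,\dots,\pi_{2k+2}),
\end{equation}
where $\Psi$ is a Boolean combination of comparisons between coordinates of the $\pi_j$.
\end{description}
The $Q'_j$ and $\Psi$ do not depend on the coefficients of $F$. If $F$ has integer coefficients then so does $f$, and the algorithm runs in polynomial time on a Turing machine.
\end{theorem}

Section~\ref{proof} contains the proofs of the three theorems. A lemma marked with $\diamondsuit$ is used there and proved in Section~\ref{aux}.

\subsection{Relations with previous work}

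The closest result over the reals is due to Basu and Zell \cite{BZ}. They showed that a \emph{compact} version of $\PHR$ reduces in polynomial time to the computation of Betti numbers. Their oracle is not a counting function. It is PSPACE-hard on integer inputs \cite{BC06}, so their reduction gives no bound below PSPACE. Theorem~\ref{bss} uses genuine counting and needs no compactness. It does fall short of the literal analogue $\PHR\subseteq\PR^{\SP}$, which we do not prove.

In the Turing model, the classical upper bound for $\Sigma_k\R$ is PSPACE \cite{Renegar}. The counting hierarchy entered numerical computation with \cite{ABKM}. It was recently shown to contain Hilbert's Nullstellensatz \cite{AGS}; see \cite{AGOS} for further problems on complex varieties. A preprint of OpenAI \cite{OpenAI} places existential and existential--universal real sentences in CH. We also recall, but could not verify, an announcement by A.~Meiburg of related inclusions, at a level that grows with the number of blocks. The point of Theorem~\ref{turing}(i) is that one level serves for all $k$. Part (ii) is a by-product, and Lemma~\ref{names}, on which it rests, may overlap with these works. We have not tried to optimize $c$.

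Several ingredients come from elsewhere. Merging infinitesimals by repeated squaring, as in Step 1, is used in \cite{BC09,SS}. The convex combinations of Step 2 are a smooth version of the joins of \cite{BZ}. Lemma~\ref{link} is the usual linking principle of critical point theory. In Section~\ref{aux}, computing in constant depth through power sums follows \cite{AW}. Telling roots apart by their derivatives is the idea of Thom encodings \cite{BPR}, and extracting a dominant root is Bernoulli's method.

\section{Proof of the main results}\label{proof}

Step 1 replaces the sentence by a game on cubes that depends on a small parameter. Steps 2 and 3 construct finite sets of candidate moves, and Step 4 shows that the winner needs no other moves. Step 5 completes the proof of Theorem~\ref{main}. Steps 6 and 7 deduce Theorems~\ref{bss} and~\ref{turing}.

Let $n$ be the size of the input. We write $\poly$ for a polynomial in $n$ that depends only on $k$ and may change from one occurrence to the next. A circuit of size $\poly$ computes a polynomial of degree at most $2^{\poly}$. Call a formula \emph{tame} if it has a bounded number of quantifier blocks, $\poly$ many variables and polynomials, and degrees at most $2^{\poly}$. Its coefficients may be arbitrary real numbers.

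\begin{lemma}\label{bounds}
There is $E=2^{\poly}$, depending only on the bounds in the definition of tameness, such that (i) and (ii) hold.
\begin{description}
\item[(i)] A set with empty interior that is defined by a tame formula lies in the zero set of a nonzero polynomial of degree less than $E$.
\item[(ii)] If $h:(0,\infty)\to\R$ has a graph defined by a tame formula, and $h(\eps)\neq0$ for all small $\eps$, then $|h(\eps)|/\eps^E\to\infty$ as $\eps\to0$.
\item[(iii)] If a finite subset of $\R$ is defined by a tame formula with integer coefficients of at most $2^{\poly}$ bits, then its nonzero elements have absolute value between $2^{-2^{\poly}}$ and $2^{2^{\poly}}$. \hfill$\diamondsuit$
\end{description}
\end{lemma}

\step{1} We remove the unbounded quantifiers. Let $I=[-1,1]$. A \emph{game} with $r$ blocks consists of a continuous payoff $P(z_1,\dots,z_r)$, with $z_j\in I^{m_j}$, and an assignment of each block to one of two players, Max and Min. Its \emph{value} is
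$$\mathop{\rm opt}_{z_1}\cdots\mathop{\rm opt}_{z_r}P(z_1,\dots,z_r),$$
where each opt is $\max$ or $\min$ according to the owner of the block. If the payoff depends continuously on parameters, so does the value. Both ``value $\ge c$'' and ``value $\le c$'' are formulas with $r$ blocks. Hence Lemma~\ref{bounds} applies to the values of the games below.

Let $\varphi_j(x_1,\dots,x_j)$ be the formula obtained by deleting the first $j$ quantifiers of \eqref{sentence}. For $j=k,\dots,0$ we construct a game with $2(k-j)$ blocks and polynomial payoff $P_j(x_1,\dots,x_j,\eps;z)$, whose value $g_j$ has the following property.
\begin{quote}
For each $(x_1,\dots,x_j)$ and all sufficiently small $\eps>0$, the number $g_j(x_1,\dots,x_j,\eps)$ is positive if $\varphi_j$ is true and negative if $\varphi_j$ is false.
\end{quote}
The polynomial $P_j$ will have degree at most $8$ in $(x_1,\dots,x_j)$. Its coefficients, which are polynomials in $(\eps,z)$, will be given by circuits of size $\poly$ that take the coefficients of $F$ as inputs.

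Start with $P_k=\eps-F^2$. Suppose $P_j$ has been constructed and $Q_j=\exists$. Fix $x'=(x_1,\dots,x_{j-1})$ and put, for $\delta>0$,
$$h(\delta)=\max_{u\in I^{n_j}}\ \min_{s\in I}\ \delta^8g_j(x',u/\delta,\delta s^2).$$

If $\varphi_{j-1}(x')$ is true, there are $x_j$ and $\eps_1>0$ such that $g_j(x',x_j,\eps)\ge0$ for $0\le\eps\le\eps_1$. Taking $u=\delta x_j$ shows that $h(\delta)\ge0$ for all small $\delta$.

If $\varphi_{j-1}(x')$ is false, the inner minimum is negative for every $u$, as one sees by taking $s\neq0$ small. By compactness, $h(\delta)<0$ for every $\delta>0$. Lemma~\ref{bounds}(ii) then gives $h(\delta)+\delta^E<0$ for all small $\delta$, with $E$ independent of $x'$.

We may therefore take
$$P_{j-1}(x',\delta;u,s,z)=\delta^8P_j(x',u/\delta,\delta s^2;z)+\delta^E,$$
where Max chooses $u$, then Min chooses $s$, and then the old game is played. This is a polynomial of the required form, with $\delta^E$ computed by repeated squaring. If $Q_j=\forall$, exchange the owners of $u$ and $s$ and subtract $\delta^E$ instead.

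Let $\sigma=1$ if \eqref{sentence} is true and $\sigma=-1$ otherwise. We apply Lemma~\ref{bounds}(ii) once more, to $g_0$, and put $P=P_0/\eps^E$ for the resulting $E$. This gives a game with $r=2k$ blocks and payoff $P(\eps;z)$, whose value $v_0(\eps)$ satisfies
\begin{equation}\label{limit}
\sigma v_0(\eps)\to+\infty\qquad\text{as }\eps\to0^+.
\end{equation}
We denote by $m$ the total number of scalar variables in $z$.

\step{2} We next make the strategies continuous. Consider any game with at most $r$ blocks whose payoff is given by a circuit, possibly with parameters. Let $\T=\R/2\pi\Z$. Writing each scalar move as a cosine, we may assume that each block ranges over a torus.

We modify the blocks one after another, from first to last. When we reach block $j$, let $x\in\T^d$ denote all the earlier moves and let $R(x,z_j,\dots,z_r)$ be the current payoff. For $\lambda=(\lambda_0,\dots,\lambda_{d-1})\in\T^d$ put
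$$q_i=\frac{1+\cos\lambda_i}2\quad(i<d),\qquad q_d=1,\qquad p_i(\lambda)=q_i\prod_{l<i}(1-q_l).$$
The weights $p_0,\dots,p_d$ are nonnegative and add up to $1$. Replace the payoff by
\begin{equation}\label{mix}
\sum_{i=0}^dp_i(\lambda)\,R(x,z_j^i,\dots,z_r^i).
\end{equation}
The new block $j$ is $(\lambda,z_j^0,\dots,z_j^d)$. For $l>j$ the new block $l$ is $(z_l^0,\dots,z_l^d)$. The owners do not change.

Let $H(x,z_j)$ be the value of the old game after block $j$ has been played. The summands of \eqref{mix} involve disjoint sets of later variables, so the later maxima and minima can be taken term by term. The value of the new game after block $j$ is thus $\sum_ip_i(\lambda)H(x,z_j^i)$. Optimizing over the new block $j$ gives $\mathop{\rm opt}_zH(x,z)$. Hence the values of all positions before block $j$ are unchanged. What we have gained is the following.

\begin{lemma}\label{select}
Let $H:\T^d\times\T^e\to\R$ be continuous and let $\tau>0$. There are continuous maps $\lambda:\T^d\to\R^d$ and $z^0,\dots,z^d:\T^d\to\R^e$ such that, for all $x$,
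$$\sum_{i=0}^dp_i(\lambda(x))\,H(x,z^i(x))\le\min_zH(x,z)+\tau.\eqno\diamondsuit$$
\end{lemma}

The analogous statement for maxima follows by changing signs. So the owner of block $j$ has a continuous strategy that loses at most $\tau$. Later modifications do not affect this, since they preserve the values of earlier positions.

One modification takes a total of $M$ variables to at most $(M+2)^2$. After at most $r$ of them, we have a payoff $G(w)$ on a torus $\T^M$ with $M\le\poly$, given by a circuit of size $\poly$ in the cosines of the $w_i$. The new game has the same value $h$ as the old one. The construction of $G$ does not depend on the values of the parameters.

Write $\T^M=\T^-\times\T^+$, where $\T^-$ collects the moves of Min and $\T^+$ those of Max. Fix the parameters and $\tau>0$. Let Min follow continuous strategies that lose at most $\tau/r$ in each block. The resulting play is a continuous function $\alpha:\T^+\to\T^M$ of the moves of Max. In the same way we get $\beta:\T^-\to\T^M$. They satisfy
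\begin{equation}\label{ab}
G\circ\alpha\le h+\tau,\qquad G\circ\beta\ge h-\tau.
\end{equation}
The strategies of Lemma~\ref{select} take values in Euclidean spaces, so they can be scaled to zero. Therefore $\alpha$ and $\beta$ are homotopic to the coordinate inclusions of $\T^+$ and $\T^-$.

\step{3} We now produce the candidate moves. Suppose that the game of Step 2 has a distinguished parameter $t$, which ranges over $D=(0,1]$ or $D=I$. The other parameters are kept fixed. The payoff will be $P$ with some of its variables frozen, so it is smooth on an open interval containing $D$. Let $h(t)$ be the value, and let $G(t,w)$ be the payoff constructed in Step 2. For $\ell=(a,b,\theta)\in\R^M\times\R^M\times\R$ put
$$\Gamma_\ell(t,w)=G(t,w)+\sum_{i=1}^M(a_i\cos w_i+b_i\sin w_i)-\theta,\qquad\Phi_\ell=(\Gamma_\ell,\nabla_w\Gamma_\ell).$$
Then $\Phi_\ell=0$ is a system of $M+1$ equations in the $M+1$ unknowns $(t,w)$. A zero is \emph{nondegenerate} if the Jacobian determinant does not vanish there.

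The derivative of $\Phi$ with respect to $\ell$ is everywhere onto. Indeed, $\theta$ moves only the first component, and moving $(a_i,b_i)$ in the direction $(-\sin w_i,\cos w_i)$ moves only $\partial\Gamma_\ell/\partial w_i$. By the parametric Sard theorem, the set of $\ell$ for which $\Phi_\ell$ has a degenerate zero has measure zero. In the coordinates $(\cos w,\sin w)$ this set is defined by a tame formula. By Lemma~\ref{bounds}(i), it lies in the zero set of a nonzero polynomial of degree less than some $E'=2^{\poly}$. The number $E'$ does not depend on the fixed parameters.

Choose $L\le\poly$ so that every interval of length $1/(8M+8)$ contains at least $E'$ points of $2^{-L}\Z$. Define
$$Z(h)=\Big\{(\ell,t,w):\ \begin{array}{l}\ell\in2^{-L}\Z^{2M+1},\ \ \|\ell\|_\infty\le m+3,\ \ t\in D,\\ (t,w)\text{ is a nondegenerate zero of }\Phi_\ell\end{array}\Big\}.$$
For each $\ell$, the nondegenerate zeros form a discrete semialgebraic set. Hence $Z(h)$ is finite, for all values of the fixed parameters. We claim that it detects the variations of $h$:

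\begin{quote}
$(*)$\quad Let $J\subset D$ be a compact interval. If the values of $h$ at the endpoints of $J$ are consecutive integers of absolute value at most $m+2$, then $Z(h)$ contains a triple with $t\in J$.
\end{quote}

The claim rests on the following lemma.

\begin{lemma}\label{link}
Let $J$ be a compact interval with endpoints $t_0,t_1$, in either order, and let $\Gamma$ be smooth on $J\times\T^M$. Let $\alpha:\T^+\to\T^M$ and $\beta:\T^-\to\T^M$ be homotopic to the coordinate inclusions. Suppose that $\Gamma(t_0,\cdot)<0$ on the image of $\alpha$ and $\Gamma(t_1,\cdot)>0$ on the image of $\beta$. Then $\Gamma$ and $\nabla_w\Gamma$ have a common zero in $J\times\T^M$. \hfill$\diamondsuit$
\end{lemma}

To prove $(*)$, let $h(t_0)=q$ and $h(t_1)=q+1$. Consider the cube of side $1/(8M+8)$ centered at $(0,0,q+\frac12)$. It contains at least $E'$ grid points in each direction, and a nonzero polynomial of degree less than $E'$ cannot vanish on all of them. So the cube contains a grid point $\ell$ for which all zeros of $\Phi_\ell$ are nondegenerate. For this $\ell$,
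$$\sum_i(|a_i|+|b_i|)\le\tfrac18,\qquad|\theta-q-\tfrac12|\le\tfrac1{16}.$$
Apply \eqref{ab} with $\tau=1/8$, taking $\alpha$ for the parameter $t_0$ and $\beta$ for the parameter $t_1$. Then $\Gamma_\ell(t_0,\cdot)<0$ on the image of $\alpha$, and $\Gamma_\ell(t_1,\cdot)>0$ on the image of $\beta$. By Lemma~\ref{link}, $\Phi_\ell$ has a zero with $t\in J$. This proves $(*)$.

\step{4} We return to the game of Step 1 and restrict its moves. Let $t_1,\dots,t_m$ be its scalar variables, in the order of play. Let $v_i(\eps,t_1,\dots,t_i)$ be the value after $i$ of them have been chosen, so that $v_m=P$. Each $v_i$ is the value of a game with at most $r$ blocks, so Step 3 applies to it.

Call $\eps$ \emph{legal} if $\eps=1$ or if $\eps$ is the $t$-coordinate of a triple in $Z(v_0)$, with $D=(0,1]$. Given $\eps,t_1,\dots,t_{i-1}$, call $t_i$ \emph{legal} if $t_i=0$ or if $t_i$ is the $t$-coordinate of a triple in $Z\big(v_i(\eps,t_1,\dots,t_{i-1},\cdot)\big)$, with $D=I$.

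Let $\eps_*$ be the smallest legal $\eps$. Then
\begin{equation}\label{start}
\sigma v_0(\eps_*)\ge m+1.
\end{equation}
Otherwise, by \eqref{limit}, the function $\sigma v_0$ would take the values $m+2$ and $m+1$ at two points of $(0,\eps_*)$. By $(*)$ there would be a legal $\eps$ between them, which is impossible.

Call Max the \emph{winner} if $\sigma=1$, and Min otherwise. We claim that, using only legal moves, the winner can ensure
\begin{equation}\label{inv}
\sigma v_i(\eps_*,t_1,\dots,t_i)\ge m+1-i\qquad(0\le i\le m).
\end{equation}
The case $i=0$ is \eqref{start}. A move of the opponent cannot decrease $\sigma v$. Suppose that move $i$ belongs to the winner, and put
$$g(t)=\sigma v_i(\eps_*,t_1,\dots,t_{i-1},t),\qquad b=m+1-i.$$
By induction, $g(t^*)\ge b+1$ for some $t^*\in I$. If $g(0)\ge b$, the winner plays $0$. Otherwise, walk from $0$ to $t^*$. Let $t''$ be the first point where $g=b+1$, and let $t'$ be the last point before $t''$ where $g=b$. On the interval between $t'$ and $t''$ we have $g\ge b$. By $(*)$ this interval contains a legal move. This proves \eqref{inv}.

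For $i=m$, inequality \eqref{inv} says that $\sigma P\ge1$. We conclude that \eqref{sentence} is true if and only if Max can force $P>0$ when $\eps=\eps_*$ and both players are restricted to legal moves.

\step{5} We finish the proof of Theorem~\ref{main}. A \emph{record} is a real vector that lists
\begin{itemize}
\item a sequence $(\eps,t_1,\dots,t_m)$ of legal choices;
\item for each choice, a vector $(\ell,\cos w,\sin w)$ that certifies its legality, or a vector of zeros if the choice is the default value $\eps=1$ or $t_i=0$;
\item the payoff $P(\eps;t_1,\dots,t_m)$, and a coordinate equal to $0$.
\end{itemize}
The set of records is finite by Step 3. It is nonempty, and every legal partial play extends to a record, because the default is always legal.

A machine without constants recognizes records in polynomial time. It builds the circuits of Steps 1 and 2, differentiates them, and evaluates the maps $\Phi_\ell$ and their Jacobian determinants. It tests that $\ell$ lies on the grid by binary search. Such a machine is simulated by a uniform family of circuits with gates $+,-,\times$ and sign tests \cite{BCSS}.

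Introduce a variable and an equation for each gate, and require the output to be $1$. A sign test, whose output $b$ is $1$ if $x\ge0$ and $0$ otherwise, is encoded with one extra variable $y$ by
$$b^2=b,\qquad b(x-y^2)=0,\qquad(1-b)(xy^2+1)=0.$$
Lower the degrees to two by introducing variables for products. This yields a quadratic system $f$ whose real zero set $V$ projects onto the set of records with finite fibers. The coefficients of $f$ are small integers or coefficients of $F$.

For $\pi,\pi'\in V$, write $\pi\sim_j\pi'$ if they have the same $\eps$ and the same first $j$ blocks of moves. Let $Q''_j$ be $\exists$ if block $j$ belongs to Max, and $\forall$ otherwise. Legality depends on the earlier moves but not on their certificates. So, by Step 4, sentence \eqref{sentence} is equivalent to
$$\exists\pi_0\ \Big[\big(\forall\pi\ \ \eps(\pi_0)\le\eps(\pi)\big)\ \wedge\ \big(Q''_1\pi_1\sim_0\pi_0\big)\cdots\big(Q''_r\pi_r\sim_{r-1}\pi_{r-1}\big)\ \ P(\pi_r)>0\Big],$$
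with all variables ranging over $V$. Since $r=2k$, the prenex form of this sentence is of the type \eqref{finite}. \hfill$\square$

\step{6} We prove Theorem~\ref{bss}. It suffices to decide $k$-block sentences, for each fixed $k$. Let $V\subset\R^N$ be given by Theorem~\ref{main}. Since $V$ is finite and defined by quadratic equations, $\#V\le3^N$ by \cite{Milnor}. Order $\R^N$ lexicographically. The number $\#V$ and the rank
$$\mathrm{rk}(\pi)=\#\{\pi'\in V:\pi'\le\pi\}$$
are functions in $\SP$ of $F$ and of $(F,\pi)$, respectively.

For $1\le\nu\le3^N$, let $\pi[\nu]$ be the point of $V$ of rank $\min(\nu,\#V)$. Let $O_F$ be the Boolean oracle that, given $(\nu,i,\nu',j)$ in binary, tells whether $\pi[\nu]_i\le\pi[\nu']_j$. Replacing each $\pi_j$ by an index turns \eqref{finite} into a sentence with $2k+2$ quantifiers over bit strings, relative to $O_F$. By \eqref{toda}, it is decided in $\mathrm P^{\#\mathrm P^{O_F}}$, by machines that do not depend on $F$.

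It remains to see that the number of accepting paths of a nondeterministic polynomial time machine with oracle $O_F$ is a function in $\SP^{\SP}$. As a real witness, take the bits describing the path together with the points $\pi[\nu]$ and $\pi[\nu']$ for each query on it, padded with zeros. A claim that $\pi=\pi[\nu]$ is verified by checking
$$f(\pi)=0\qquad\text{and}\qquad\mathrm{rk}(\pi)=\min(\nu,\#V).$$
Each accepting path has exactly one witness, so the two counts agree. The deterministic machine can ask its own queries to $O_F$ through such counts. \hfill$\square$

\step{7} We prove Theorem~\ref{turing}. Here the ranks are replaced by names that can be handled in CH. The following lemma does not involve $k$.

\begin{lemma}\label{names}
There is a language $O\in\mathrm{CH}$ with the following property. Let $f$ be a system of quadratic equations with integer coefficients whose real zero set $V$ is finite. Then certain strings, of length polynomial in the size of $f$, are \emph{names}. Each name $\nu$ designates a point $\pi(\nu)\in V$, and each point of $V$ has a name. Given $f$, the oracle $O$ answers the questions ``is $\nu$ a name?'' and ``is $\pi(\nu)_i\le\pi(\nu')_j$?''. \hfill$\diamondsuit$
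\end{lemma}

Let $O\in\mathrm C_{c_0}\mathrm P$. For integer inputs, we let the quantifiers of \eqref{finite} range over names. Then \eqref{toda} gives, for every $k$,
$$\Sigma_k\R\subseteq\mathrm{PH}^O\subseteq\mathrm P^{\#\mathrm P^O}\subseteq\mathrm C_{c_0+2}\mathrm P.$$
This proves (i).

For (ii), introduce variables for products to make the system quadratic. This does not change the number of real zeros. The zero set is infinite exactly when one of its coordinate projections contains an interval. That is a sentence with three blocks, so it is decided by (i). If the zero set is finite, its cardinality is the number of names $\nu$ such that no smaller name designates $\pi(\nu)$. This is a function in $\#\mathrm P^{\mathrm{NP}^O}$. \hfill$\square$

\section{Auxiliary lemmas}\label{aux}

We now prove the lemmas marked with $\diamondsuit$.

\proofof{Lemma~\ref{bounds}} We use quantifier elimination \cite{Renegar,BPR} in the following form. A formula with $\omega$ blocks, $p\ge2$ variables and $s$ polynomials of degree at most $d\ge2$ is equivalent to a quantifier-free formula in which the number and the degrees of the polynomials are at most $(sd)^{p^{O(\omega)}}$. If the coefficients are integers, their bit size grows by at most a factor of the same form. For a tame formula this bound is $2^{\poly}$.

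At each point of a set with empty interior, one of the nonzero polynomials of the quantifier-free formula vanishes. Their product gives (i). Part (iii) follows in the same way from Cauchy's bounds on roots.

For (ii), part (i) gives a nontrivial relation $\sum_iR_i(\eps)h(\eps)^i=0$ of degree less than $E$. By Puiseux's theorem, $h(\eps)\sim c\,\eps^q$ with $c\neq0$. Two nonzero terms of the relation must have the same order at $0$. So $(i'-i)q=\mathrm{ord}\,R_i-\mathrm{ord}\,R_{i'}$ for some $i\neq i'$, and hence $q<E$. \hfill$\square$

\proofof{Lemma~\ref{select}} Choose $\eta>0$ so that $|H(x,z)-H(x',z)|<\tau/2$ for all $z$ whenever $x$ and $x'$ are at distance at most $\eta$. There is a cover of $\T^d$ by closed sets $C_0,\dots,C_d$, each of which is a finite disjoint union of closed pieces of diameter at most $\eta$. For instance, take a fine triangulation, and let $C_i$ be the union of the closed stars, in the second barycentric subdivision, of the barycenters of the $i$-simplices.

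On each piece of $C_i$, pick a point $x_0$, and let $z^i$ be a constant in $\R^e$ that minimizes $H(x_0,\cdot)$. Extend $z^i$ to a continuous map $\T^d\to\R^e$ by Tietze's theorem. The open set
$$U_i=\{x:H(x,z^i(x))<\min_zH(x,z)+\tau\}$$
contains $C_i$. For $i<d$, choose a continuous $q_i:\T^d\to[0,1]$ equal to $1$ on $C_i$ and to $0$ outside $U_i$. Put $\lambda_i=\arccos(2q_i-1)$.

If $i<d$ and $p_i(\lambda(x))>0$, then $x\in U_i$. If $p_d(\lambda(x))>0$, then $x$ lies in none of $C_0,\dots,C_{d-1}$, so $x\in C_d\subset U_d$. Thus every term with positive weight satisfies the required bound. \hfill$\square$

\proofof{Lemma~\ref{link}} Suppose that $\nabla_w\Gamma\neq0$ on the compact set $\{\Gamma=0\}$. Let $\chi(t,w)$ be a smooth function that equals $1$ near this set and is supported where $\nabla_w\Gamma\neq0$. Along the solutions of
$$\dot w=-\chi\,\partial_t\Gamma\,\frac{\nabla_w\Gamma}{\|\nabla_w\Gamma\|^2}$$
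we have $d\Gamma/dt=(1-\chi)\,\partial_t\Gamma$, which vanishes near $\{\Gamma=0\}$. So the sign of $\Gamma$ is constant along solutions.

Flowing from $t_0$ to $t_1$ deforms $\alpha$ into a map on whose image $\Gamma(t_1,\cdot)<0$. This image is disjoint from the image of $\beta$. But the two maps represent the classes of complementary coordinate subtori, whose intersection number modulo $2$ is $1$. This is a contradiction. \hfill$\square$

\bigskip
The proof of Lemma~\ref{names} needs some preparation. From now on, $n$ is the length of the input and $\poly$ does not depend on $k$.

A family of integers of at most $2^{\poly}$ bits, indexed by the input and by strings of length $\poly$, is \emph{explicit} if the signs and the individual bits can be computed in CH. Iterated addition, iterated multiplication and division of integers are in uniform $\mathrm{TC}^0$ \cite{HAB}. It follows that explicit families are closed under sums and products of $2^{\poly}$ terms and under division with remainder, and that they can be compared in CH \cite{ABKM,Bu,KP}.

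These closure properties extend to Gaussian rationals, represented as fractions. By Kronecker substitution they extend to polynomials in $\poly$ variables, of degree at most $2^{\poly}$, with explicit coefficients. We call such polynomials explicit too. We will apply the closure properties only a bounded number of times in succession.

\begin{lemma}\label{trace}
Let $g_j=x_j^d-h_j(x_1,\dots,x_N)$, for $1\le j\le N$, be explicit polynomials with $\deg h_j<d$. Let $A$ be an explicit polynomial in $x$ and possibly in further variables. Then $\sum_\xi A(\xi)$ and $\prod_\xi A(\xi)$ are explicit, where $\xi$ runs over the $d^N$ complex zeros of $g$, counted with multiplicity.
\end{lemma}

\begin{proof}
Let $\mathcal J$ be the Jacobian determinant of $g$. It is explicit, being a signed sum of $N!$ products. By the logarithmic residue formula on a large torus \cite{AY}, the sum $\sum_\xi A(\xi)$ is the coefficient of $(x_1\cdots x_N)^{-1}$ in
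$$A\,\mathcal J\,\prod_{j=1}^N\ \sum_{s\ge0}h_j^s\,x_j^{-d(s+1)}.$$
Comparing total degrees shows that only $s\le\deg A$ contributes. So the sum is explicit.

Put $\mu=d^N$. The product is, up to sign, the coefficient of $Y^\mu$ in
$$\prod_\xi\big(1-YA(\xi)\big)\equiv\sum_{l=0}^\mu\frac1{l!}\Big(-\sum_{s=1}^\mu\frac{Y^s}s\sum_\xi A(\xi)^s\Big)^l\pmod{Y^{\mu+1}}.\qedhere$$
\end{proof}

Two roots of a polynomial can be extremely close. The next lemma shows that some derivative nevertheless takes visibly different values at them, in relative terms.

\begin{lemma}\label{thom}
Let $\xi\neq\xi'$ be complex roots of a polynomial $p$ of degree $\mu$. There is $l<\mu$ such that
$$0<\max\big(|p^{(l)}(\xi)|,|p^{(l)}(\xi')|\big)\le7\mu\,|p^{(l)}(\xi)-p^{(l)}(\xi')|.$$
\end{lemma}

\begin{proof}
Let $a_i$ and $a_i'$ be the Taylor coefficients of $p$ at $\xi$ and at $\xi'$. Put $u=\xi'-\xi$ and $R=3\mu|u|$. Since $a_0=0$, the maximum $A>0$ of the numbers $|a_i|R^i$ is attained at an index $i=l+1\ge1$. We have
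$$a_l'-a_l=\sum_{s=1}^{\mu-l}\binom{l+s}s a_{l+s}u^s.$$
The first term has modulus $B=(l+1)AR^{-l}/(3\mu)$. Since $\binom{l+s}s\le(l+1)\mu^{s-1}$, the term of index $s$ has modulus at most $3^{1-s}B$. Therefore $|a_l'-a_l|\ge B/2$, which is positive and at least $|a_l|/(6\mu)$. The lemma follows from $|a_l'|\le|a_l|+|a_l'-a_l|$.
\end{proof}

\begin{lemma}\label{roots}
Let $p\in\Z[T]$ be monic and explicit, and let $\eta=2^{-2^{\poly}}$. There is an explicit family of Gaussian rationals $\zeta_\nu$, indexed by strings $\nu$ of length $\poly$, such that every complex root of $p$ is within $\eta$ of some $\zeta_\nu$.
\end{lemma}

\begin{proof}
Let $\mu=\deg p$. We construct a rational function, with a short description, that spreads the roots apart.

A value $p^{(l)}(\xi)$ at a root is an algebraic integer, and its conjugates are values at other roots. Hence there is an integer $\Lambda=2^{\poly}$ such that all roots have modulus at most $2^\Lambda$, and all nonzero values $p^{(l)}(\xi)$ have modulus in $[2^{-\Lambda},2^\Lambda]$.

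List the polynomials $2^jp^{(l)}$, for $l<\mu$ and $|j|\le\Lambda$, as $\phi_\gamma$ with $\gamma\in\{0,1\}^e$. Here $e\le\poly$, and the list is padded with zeros. By Lemma~\ref{thom}, for any two distinct roots there is $\gamma$ such that
$$|\phi_\gamma(\xi)|\le2,\qquad|\phi_\gamma(\xi')|\le2,\qquad|\phi_\gamma(\xi)-\phi_\gamma(\xi')|\ge1/(7\mu).$$

There are at most $\mu2^e$ values $\phi_\gamma(\xi)$. So some positive multiple $b$ of $3$, with $b\le B:=3(\mu2^e+1)$, is at distance at least $1$ from all of them. The functions $u_\gamma=1/(\phi_\gamma-b)$ are bounded by $1$ on the roots. At any two distinct roots, the values of one of them differ by at least
$$\Delta_0=\frac1{7\mu(B+2)^2}.$$

For $s\in\{1,\dots,S\}^e$ put $\psi=\sum_\gamma s_1^{\gamma_1}\cdots s_e^{\gamma_e}\,u_\gamma$. We use the following fact. If a complex multilinear polynomial in $e$ variables has a coefficient of modulus at least $\Delta_0$, then its modulus is at least $\Delta_0(4S)^{-e}$ outside a fraction $e/S$ of this grid. This follows by induction on $e$, because when $\max(|X|,|Y|)\ge\Delta'$, at most one $s\in\{1,\dots,S\}$ satisfies $|X+sY|<\Delta'/(4S)$. Indeed, two such values would give $|Y|<\Delta'/(2S)$ and then $|X|<\Delta'$.

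Take $S=e\mu^2+1$ and apply this fact to $\psi(\xi)-\psi(\xi')$ for all pairs of distinct roots. We find $s$ such that the values of $\psi$ at distinct roots are at least $\Delta=\Delta_0(4S)^{-e}$ apart. These values are bounded by $(2S)^e$. Both $(2S)^e$ and $1/\Delta$ are at most $2^{\poly}$.

Given a root $\xi$, there is therefore a Gaussian rational $a$, of $\poly$ bits, with $0<|\psi(\xi)-a|\le\Delta/4$. At every other root, $|\psi-a|$ is at least three times as large. For $\nu=(b,s,a)$ put
$$\zeta_\nu=\frac{\sum_i\xi_i\,(\psi(\xi_i)-a)^{-K}}{\sum_i(\psi(\xi_i)-a)^{-K}},$$
where $\xi_1,\dots,\xi_\mu$ are the roots with multiplicity. Then
$$|\zeta_\nu-\xi|\le\frac{2^{\Lambda+1}\mu\,3^{-K}}{1-\mu\,3^{-K}}\le\eta$$
for a suitable $K=2^{\poly}$.

It remains to compute $\zeta_\nu$. Clearing the denominators $\phi_\gamma-b$, we write $(\psi-a)^{-K}=U/W$ with explicit polynomials $U$ and $W$. For the $\nu$ just constructed, $W$ vanishes at no root. So $\zeta_\nu$ is the quotient of the coefficients of $y$ in
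$$\prod_i\big(W(\xi_i)+y\,\xi_iU(\xi_i)\big)\qquad\text{and}\qquad\prod_i\big(W(\xi_i)+y\,U(\xi_i)\big).$$
We take this quotient as the definition of $\zeta_\nu$ for arbitrary $\nu$, with $\zeta_\nu=0$ when the denominator vanishes. It is explicit by Lemma~\ref{trace} with $N=1$.
\end{proof}

\proofof{Lemma~\ref{names}} Let $V\subset\R^N$ and $\Theta=\sum_if_i^2$. All norms and distances are taken in the maximum norm.

By Lemma~\ref{bounds}(iii) there is $\rho=2^{-2^{\poly}}\le1/2$ such that the points of $V$ have norm at most $1/\rho$, and any two coordinates of points of $V$ are either equal or more than $10\rho$ apart. The minimum of $\Theta$ on the compact set
$$\{x:\|x\|\le2/\rho,\ \mathrm{dist}(x,V)\ge\rho\}$$
is positive. By Lemma~\ref{bounds}(iii) again, it is at least some $\theta=2^{-2^{\poly}}$.

Call $x\in\R^N$ \emph{accurate} if $\|x\|\le2/\rho$ and $\Theta(x)<\theta$. An accurate point is within $\rho$ of a unique point of $V$. If accurate points $x,x'$ approximate $\pi,\pi'\in V$, then
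\begin{equation}\label{compare}
\pi_i\le\pi'_j\iff x_i\le x'_j+4\rho.
\end{equation}

Choose an integer $C=2^{2^{\poly}}$ with $C\theta>N\rho^{-6}$, and consider the function
$$C\,\Theta(x)+\tfrac16\sum_ix_i^6.$$
At a point $\pi\in V$ it is less than $C\theta/2$. On the boundary of the cube of radius $\rho$ around $\pi$ it is at least $C\theta$. So it has a minimizer $x^*$ in the interior of this cube. This point satisfies $\Theta(x^*)<\theta/2$ and
\begin{equation}\label{crit}
x_j^5+C\,\partial_j\Theta(x)=0\qquad(1\le j\le N).
\end{equation}
On $\{\|x\|\le2/\rho\}$ the Lipschitz constant of $\Theta$ is at most $2^{2^{\poly}}$. Hence there is $\eta=2^{-2^{\poly}}$ such that every real point within $\eta$ of $x^*$ is accurate and approximates $\pi$.

Since $\deg\partial_j\Theta\le3$, Lemma~\ref{trace} applies to the system \eqref{crit}. So the polynomials $\chi_j(T)=\prod_\xi(T-\xi_j)$, with $\xi$ running over its complex zeros, are explicit. They are monic with integer coefficients, because $\chi_j$ is the characteristic polynomial of multiplication by $x_j$ on the quotient of $\Z[x]$ by \eqref{crit}, which is a free $\Z$-module.

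Let $\zeta^{(j)}$ be the family that Lemma~\ref{roots} associates with $\chi_j$ and $\eta$. For $\nu=(\nu_1,\dots,\nu_N)$ put
$$x(\nu)=\big(\mathrm{Re}\,\zeta^{(1)}_{\nu_1},\dots,\mathrm{Re}\,\zeta^{(N)}_{\nu_N}\big).$$
Declare $\nu$ to be a name if $x(\nu)$ is accurate, and let $\pi(\nu)$ be the point of $V$ that it approximates. Every $\pi\in V$ has a name, since each $x^*_j$ is a root of $\chi_j$. Testing accuracy and testing \eqref{compare} are comparisons of explicit rational numbers, so both are in CH. \hfill$\square$

\end{document}
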